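# The Derrida–Retaux exponent for the disordered pinning and copolymer models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical behaviour of the disordered copolymer model with loop exponent $\alpha>0$, and of the disordered pinning model whenever its quenched and annealed critical points differ. In both cases the free energy satisfies $F(h_c+\delta)=\exp(-\delta^{-1/2+o(1)})$. Thus the transition is of infinite order, with the exponent predicted for pinning by Tang–Chaté and Derrida–Retaux. The proof does not require the value of $h_c$, and it is not perturbative in the strength of the disorder.

## 1. Introduction

Let $\tau$ be a renewal process started at $0$ whose inter-arrival law satisfies
$$K(n)>0,\qquad \sum_{n\ge1}K(n)=1,\qquad K(n)\sim c_Kn^{-(1+\alpha)},\quad \alpha>0 .$$
Let $(\omega_x)$ be i.i.d. and non-constant, with all exponential moments finite. Fix $\beta>0$ and put $\xi_x=e^{\beta\omega_x+h}/\mathbb Ee^{\beta\omega_1}$. The pinning and copolymer partition functions are
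$$Z_N^{\rm pin}=\mathbf E\Big[\prod_{x\in\tau\cap[1,N]}\xi_x;\,N\in\tau\Big],\qquad Z_N^{\rm cop}=\mathbf E\Big[\prod_{x=1}^N\xi_x^{\Delta_x};\,N\in\tau\Big].$$
Here $\Delta_x\in\{0,1\}$ is constant on each excursion $(\tau_{i-1},\tau_i]$, with values given by independent fair coins.

The free energy $F(h)=\lim N^{-1}\mathbb E\log Z_N$ is nonnegative, nondecreasing and convex. The critical point $h_c=\max\{h:F(h)=0\}$ is finite and nonnegative, and the annealed critical point is $0$. See [G] for these standard facts.

**Theorem.** *Consider the copolymer model, or the pinning model with $h_c>0$. Then*
$$\lim_{\delta\downarrow0}\frac{\log\log\big(1/F(h_c+\delta)\big)}{\log(1/\delta)}=\frac12 .$$

For the copolymer this covers all $\alpha,\beta>0$. For pinning, $h_c>0$ holds for all $\beta>0$ when $\alpha\ge1/2$; see [DGLT] and [BL, Theorem 2.1]. The condition cannot be dropped: for $\alpha<1/2$ and small $\beta$, one has $h_c=0$ and $F$ has the pure exponent $1/\alpha$ [A].

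**Previous results.** To my knowledge, the best upper bound known in this setting was the smoothing inequality $F(h_c+\delta)\le C\delta^2$ of Giacomin and Toninelli [GT], extended in [CH]. Whether the exponent $2$ can be improved is asked in [CGT].

In the physics literature, Tang and Chaté [TC] and Derrida and Retaux [DR] predicted $\exp(-c/\sqrt\delta)$ for pinning. Monthus [M1, M2] predicted $\exp(-c/\delta)$ for both models.

Berger, Giacomin and Lacoin [BGL] proved that the transition is of infinite order for the copolymer with $\alpha=0$. There $h_c=0$, and $F$ is much smaller than $\exp(-c/\delta)$. They singled out the case $\alpha>0$, where $h_c$ is not explicit, as a major open problem. Chen, Dagard, Derrida, Hu, Lifshits and Shi [CDDHLS] obtained the exponent $1/2+o(1)$ for the integer-valued toy recursion $X\mapsto(X+X'-1)_+$, whose critical point is explicit [CEGM]. Lacoin [L] proved an infinite-order transition for a different model, the directed polymer in dimension $d\ge3$.

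Both bounds in the Theorem are new. I do not prove the finer form of the conjecture, namely that $\sqrt\delta\,\log F(h_c+\delta)$ converges.

**External input.** Besides standard facts from [G], the proof uses one result, due to Bolthausen, den Hollander and Opoku [BHO]. They show that the copolymer critical point lies strictly between the annealed and the rare-stretch bounds. In our notation, for all $\alpha,\beta>0$ the copolymer satisfies
$$h_c>0,\qquad\text{and}\qquad \mathbb E\,\xi_1^{1/(1+\alpha)}<1\ \text{ at }h=h_c. \tag{1.1}$$

**Plan.** Sections 2–4 show that $F$ vanishes faster than any power. Section 5 deduces that, at some large scale, the critical system consists of rare, well separated clusters. Sections 6–9 renormalise from that scale and obtain the exponent.

Several tools have earlier sources. Lemma 1 is the rare-stretch argument [BG, GT], and the use of fractional moments follows [DGLT]. Lemma 2 uses an identity from [CEGM]. Section 4 uses a telescoping argument in the style of Dekking and Host [DH]. Sections 7–8 are guided by the continuum equation of [DR], and by the role of third moments and open paths in [CDDHLS].

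## 2. A common formulation

Put $p=1+\alpha$ and $\theta=1/p$. Intervals are intervals of integers. The positive constants $c,C$ may change from line to line.

A *polymer* $\Pi$ is a nonempty finite sequence of disjoint intervals $A_1<\dots<A_m$, called *atoms*. It *covers* the sites of its atoms, and $|\Pi|$ is the number of covered sites. Its weight is
$$W(\Pi)=\prod_{i=1}^m\Big(U(|A_i|)\prod_{x\in A_i}\xi_x\Big)\prod_{i=1}^{m-1}J(\min A_{i+1}-\max A_i).$$
For pinning, $U=\mathbf 1_{\{1\}}$ and $J=K$. For the copolymer the atoms are the excursions with $\Delta=1$, so that
$$U=K/2,\qquad J(d)=\sum_{r\ge0}2^{-r}K^{*r}(d-1)\sim2K(d)$$
(see [G, Appendix A]). In both cases $J>0$ and $J(d)\sim c_Jd^{-p}$.

Let $Y(I)$ be the total weight of the polymers contained in an interval $I$. Let $Z(I)$ be the total weight of those that cover both ends of $I$. Write $Y_n=Y([1,n])$, $Z_n=Z([1,n])$, and
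$$R_n=c_Jn^{-p}Y_n,\qquad X_n=\theta\log(1+R_n).$$
Both $Z_N^{\rm cop}$ and $Z^{\rm pin}_{N+1}/\xi_{N+1}$ equal
$$J(N+1)+\sum_{\Pi\subset[1,N]}J(\min\Pi)\,W(\Pi)\,J(N+1-\max\Pi).$$
Hence $F=\lim n^{-1}\mathbb E\log(1+Y_n)$. Since $h_c>0$,
$$\sup_n\mathbb EZ_n=\infty\quad\text{at }h=h_c. \tag{2.1}$$

*Gluing.* If $I,I'$ are adjacent intervals with at most $n$ sites each, then
$$Y(I\cup I')\ge Y(I)+Y(I')+cn^{-p}Y(I)Y(I'),\qquad Z(I\cup I')\ge J(1)Z(I)Z(I').$$

*Cutting.* Cut a polymer between two consecutive sites, splitting an atom if necessary. This gives two pieces $\Pi',\Pi''$, where an empty piece has weight $1$. The map is at most two-to-one. If one piece lies in an interval of $n$ sites, then $W(\Pi)\le Cn^pW(\Pi')W(\Pi'')$.

**Lemma 1.** *For all $h$, $n\ge2$ and $y\ge1$,*
$$\mathbb P(R_n\ge y)\le Cy^{-\theta}+nF,\qquad |\mathbb E\log(1+Y_n)-nF|\le C\log n .$$

*Proof.* Cutting into blocks of length $n$ gives $nF\le\mathbb E\log(1+Y_n)+C\log n$.

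Let $q=\mathbb P(R_n\ge y)$, and keep only the polymers that visit exactly the blocks with $R\ge y$. The mean spacing of these blocks is $1/q$. The law of large numbers and Jensen's inequality give
$$nF\ge\mathbb E[\log R_n;R_n\ge y]-pq\log(1/q)-Cq .$$
If $qy^\theta$ exceeds a large constant, this gives $nF\ge q$, which proves the first bound. Taking $y=1$ completes the second. ∎

**Lemma 2.** *There is $C_0\ge1$ such that, for all $h$ and $n,t\ge2$,*
$$nF\le e^{-C_0t\log t}\quad\Longrightarrow\quad\mathbb E[X_ne^{X_n};X_n\le t]\le C_0 .$$
*In particular, $\mathbb E[(1+Y_n)^\theta\log(e+Y_n)]\le Cn\log n$ at $h_c$.*

*Proof.* Let $R_n,R_n'$ belong to the two halves of $[1,2n]$. For a small constant $a\in(0,1]$, gluing gives
$$1+aR_{2n}\ge\max\{1,\,2^{-p}(1+aR_n)(1+aR_n')\}.$$
Put $D_j=\lfloor\theta\log_2(1+aR_{2^jn})\rfloor$. Then $D_{j+1}$ stochastically dominates $(D_j+D_j'-1)_+$, where a prime denotes an independent copy.

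Let $L=\lceil At\log t\rceil$ with $A$ a large constant. We may assume $nF\le2^{-3L}$. By Lemma 1, $\mathbb P(D_j\ge x)\le C2^{-x}$ for $j\le L$ and $x\le2L$. Define
$$E_0=D_0\wedge L,\qquad E_{j+1}=(E_j+E_j'-1)_+\wedge L,\qquad f_j=\mathbb E[(E_j-1)z^{E_j}],$$
where $z=2e^{-1/t}\in(1,2)$. By domination, $f_j\le Ct^2$ for $j\le L$.

With $S=E_j+E_j'$ we have
$$\mathbb E\big[((S-1)_+-1)z^{(S-1)_+}\big]\ge\mathbb E[(S-2)z^{S-1}]=e^{1/t}\,\mathbb E[z^{E_j}]\,f_j .$$
For $j<L$, truncation at $L$ loses at most $CL^2e^{-L/t}\le1/(2t)$. So $f_0\ge1$ would give $f_L\ge(1+1/(2t))^L\ge t^{A/4}$, which is impossible for large $A$. Hence $f_0<1$.

Finally, $D_0\log2=X_n+O(1)$. On $\{X_n\le t\}$ we have $E_0=D_0$ and $z^{D_0}\ge ce^{X_n}$. The claim follows. ∎

## 3. An insertion inequality

We use two ensembles on $[1,n]$.

- The *free* ensemble consists of all polymers and the empty configuration. Its partition function is $\mathcal Z_n=1+Y_n$.
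- The *pinned* ensemble consists of the polymers covering $1$ and $n$. Its partition function is $\mathcal Z_n=Z_n$.

Write $\langle\cdot\rangle$ for the Gibbs average. Let $y_x$ be the total weight of the polymers having an atom with right end $x$, and put $\pi_x=y_x/\mathcal Z_n$. Let $\pi_x^*$ be the Gibbs probability that $x$ is covered.

**Lemma 3.** *Let $0\le s<\sigma\le1$, and suppose $\sup_\ell\mathbb EZ_\ell^\sigma=\infty$ at $h_c$. There are $\ell$ and $C$ such that, in either ensemble, for all $n$ and all $h\in[h_c,h_c+1]$,*
$$S_n:=\sum_{x=1}^n\mathbb E[\mathcal Z_n^s\pi_x^\sigma]\ \le\ \tfrac14S_{n+\ell}+C\sum_{x=1}^n\mathbb E[\mathcal Z_n^s\pi_x^\sigma\pi_x^*].$$

*Proof.* Insert $\ell$ new sites just after $x$, with independent disorder. Let $Z'$ be the pinned partition function of the inserted block. Mark quantities of the enlarged system with a tilde. Filling the block gives $\tilde y_x\ge J(1)Z'y_x$.

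We claim that
$$\tilde{\mathcal Z}\le\big(C+\Gamma(1+\xi_x^{-1})\pi_x^*\big)\mathcal Z_n ,$$
where $C\ge1$ does not depend on $\ell$, and $\Gamma<\infty$ depends only on $\ell$ and the inserted $\omega$'s.

To see this, delete the new sites from a polymer. On polymers avoiding the block, this map is injective and shortens at most one gap. Since $J(d+\ell)\le CJ(d)$, we get the first term. If the polymer meets the block, also add the atom $\{x\}$ when $x$ is uncovered. The result covers $x$, and its number of preimages is bounded in terms of $\ell$. Gaps and atoms that reach outside the block change length by at most $\ell$. This gives the second term.

Let $\mathcal E_x=\{(1+\xi_x^{-1})\pi_x^*\le u\}$. Since $\tilde{\mathcal Z}^s\tilde\pi_x^\sigma=\tilde y_x^\sigma\tilde{\mathcal Z}^{s-\sigma}$,
$$S_{n+\ell}\ge\mathbb E\Big[\frac{(J(1)Z')^\sigma}{C+\Gamma u}\Big]\sum_x\mathbb E[\mathcal Z_n^s\pi_x^\sigma;\mathcal E_x].$$
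Choose $\ell$, and then $u>0$ small, so that the first factor is at least $4$ at $h_c$. It is then at least $4$ for larger $h$ too. By increasing $\mathbb E (Z')^\sigma$ further, we make it at least $8$.

Choose $u'>0$ with $\mathbb P(\xi_x<u')\le1/2$ for all $h\ge h_c$. The quantity $\mathcal Z_n^s\pi_x^\sigma$ is nondecreasing in $\xi_x$, so the event $\{\xi_x<u'\}$ carries at most half of its expectation. Outside this event and $\mathcal E_x$ we have $\pi_x^*\ge c$. Therefore
$$S_n\le \tfrac18S_{n+\ell}+\tfrac12S_n+C\sum_x\mathbb E[\mathcal Z_n^s\pi_x^\sigma\pi_x^*].\qquad∎$$

## 4. The transition is of infinite order

**Proposition 4.** *For small $\delta>0$, $F(h_c+\delta)\le\exp\big(-c(\log(1/\delta))^{3/2}\big)$.*

The proof follows a sampled polymer and looks at the partition function of the polymers that overlap it. A telescoping bound shows that the logarithm of this quantity varies little at most scales. Bessel's inequality shows that this is possible only if the number of scales is small.

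*Proof.* Work in the free ensemble at $h=h_c+\delta$. Sample $\omega$, and then sample $\Pi$ from the Gibbs measure. In this proof $\mathbb E$ refers to their joint law. Let $x_1<\dots<x_m$ be the right ends of the atoms of $\Pi$, and put $\bar m=\mathbb Em$.

**Step 1: choice of $n$.** Let $n_1=\lceil AF^{-1}\log(1/F)\rceil$ with $A$ a large constant, and let $n\in[n_1,2n_1]$. By Lemma 1,
$$\mathbb E\log(1+Y_n)\le C\log n, \tag{4.1}$$
and the left side exceeds its value at $h_c$ by at least $\log n$. Convexity in $h$ gives $\delta\,\mathbb E|\Pi|\ge\log n$.

For the copolymer, removing an atom $A$ shows that its Gibbs probability is at most $1\wedge Cn^p\prod_{x\in A}\xi_x$. The expectation of this is at most $Cn(\mathbb E\xi_1^\theta)^{|A|}$. By (1.1), $\mathbb E|\Pi|\le C\bar m\log n+1$ for small $\delta$. This bound is trivial for pinning. In both cases $\bar m\ge c/\delta$.

Apply Lemma 3 with $s=0$ and $\sigma=1$, as (2.1) permits. Here $S_n=\bar m$. Choose $n=n_1+j\ell$, $j\ge0$, to maximise $2^{-j}S_n$. Since $S_{n_1}\ge1$ and $S_n\le n$, we have $n\le2n_1$. Also $S_{n+\ell}\le2S_n$. So, for a constant $\kappa\in(0,1)$,
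$$\sum_x\mathbb E[\pi_x\pi_x^*]\ge2\kappa\bar m. \tag{4.2}$$

**Step 2: polymers that follow $\Pi$.** Say that a polymer $\Pi'$ *locks* $i$ if, for every $j\le i$, it covers at least $\kappa(i-j+1)$ of the sites $x_j,\dots,x_i$.

Working greedily from the right, we can cover the unlocked indices by disjoint intervals in which covered sites have density below $\kappa$. Hence the number of locked indices is at least the number of covered $x_i$, minus $\kappa m$.

Call $i$ *good* if an independent Gibbs sample locks $i$ with probability at least $\kappa/2$. By (4.2), the expected number of good indices is at least $\kappa\bar m/2$.

Let $L_i$ be the total weight of the polymers in $[1,x_i]$ that lock $i$. Cutting and gluing just after $x_i$ bound the probability of locking $i$ by $Cn^{2p}L_i/(1+Y_{x_i})$. Thus, $n$ being large,
$$L_i\ge n^{-2p-1}(1+Y_{x_i})\quad\text{for good }i. \tag{4.3}$$

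**Step 3: a tree of index intervals.** Put $D=\lceil2/\kappa\rceil$ and $q=2D+2$. Let $N$ be the largest integer with $q^N\le\kappa\bar m/8$. Then $c\log(1/\delta)\le N\le\log n$.

Divide $[1,m]$ into consecutive *windows* of $q^N$ indices, discarding the remainder. Subdivide each window $q$-adically down to singletons. Sums over $P$ will run over the non-singleton intervals so obtained, so that $\sum_P|P|\le Nm$. The children of $P$, from left to right, are $P_1,\dots,P_q$.

For an interval $Q$ in a window with first index $i_0$, set
$$G(Q)=n^{-2p-1}(1+Y_{x_{i_0}-1})+\sum_{i\in Q}L_i ,$$
and define
$$O_P=\log\frac{G(P_{D+2})}{G(P_1)} .$$
Since $G(P)\ge G(P_r)$ for all $r$,
$$q^{-1}|P|\,|O_P|\le|P|\log G(P)-\sum_r|P_r|\log G(P_r).$$
Summed within a window $[i_0,i_1]$, the right side telescopes to at most
$$q^N\big(C\log n+\log(1+Y_{x_{i_1}})-\log(1+Y_{x_{i_0}-1})\big).$$
Summing over windows and using (4.1), we obtain
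$$\mathbb E\sum_P|P|\,|O_P|\le C\bar m\log n. \tag{4.4}$$

Call $P$ *useful* if $P_{D+2}$ contains a good index. By the law of large numbers for base-$q$ digits, all but a fraction $\kappa/8$ of the indices in a window lie in $P_{D+2}$ for at least $N/(2q)$ intervals $P$. At most $q^N\le\kappa\bar m/8$ indices were discarded. Hence $\mathbb E\sum_{P\text{ useful}}|P|\ge cN\bar m$.

Take $t=C'(\log n)/N\ge1$ with $C'$ large. By (4.4),
$$\mathbb E\sum_P|P|\,\mathbf 1\{P\text{ useful},\ |O_P|\le t\}\ge cN\bar m. \tag{4.5}$$

**Step 4: Bessel's inequality.** Choose $v\in\mathbb R$ and $v'>0$ such that $\{\omega_1\le v-v'\}$ and $\{\omega_1\ge v+v'\}$ both have positive probability. Let $\phi=\mathbf 1_{(v,\infty)}$ and
$$\eta_j=\phi(\omega_{x_j})-\mathbb E\big[\phi(\omega_{x_j})\mid\Pi,(\omega_x)_{x\ne x_j}\big].$$
Put $P'=P_2\cup\dots\cup P_{D+1}$ and $P''=P_{D+3}\cup\dots\cup P_q$. Let $g_P$ be $O_P$ truncated to $[-t-1,t+1]$. We estimate in two ways the quantity
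$$\Sigma=\mathbb E\sum_Pg_P\Big(\sum_{j\in P'}\eta_j-\sum_{j\in P''}\eta_j\Big).$$

The vectors $\mathbf 1_{P'}-\mathbf 1_{P''}$ are mutually orthogonal, and $|\eta_j|\le1$. Bessel's inequality and Cauchy–Schwarz give
$$\Sigma\le(t+1)\sqrt N\,\bar m. \tag{4.6}$$

For a lower bound, condition on $\Pi$. If $j\in P''$, then $g_P$ does not depend on $\omega_{x_j}$, so $\mathbb E[g_P\eta_j\mid\Pi]=0$.

If $j\in P'$, let $\omega'$ be obtained by resampling $\omega_{x_j}$ from its conditional law. Then
$$\mathbb E[g_P\eta_j\mid\Pi]=\tfrac12\mathbb E\big[(g_P(\omega')-g_P(\omega))(\phi(\omega'_{x_j})-\phi(\omega_{x_j}))\mid\Pi\big].$$
Let $r_j$ be the fraction of $G(P_{D+2})$ that comes from terms of the $L_i$ covering $x_j$. Resampling leaves $G(P_1)$ unchanged, and it multiplies $G(P_{D+2})$ by
$$1+r_j\big(e^{\beta(\omega'_{x_j}-\omega_{x_j})}-1\big).$$
In particular the integrand above is nonnegative.

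The conditional law of $\omega_{x_j}$ has a density with respect to the law of $\omega_1$. It is proportional to $e^{\beta u}/(a_1+a_2e^{\beta u})$ for some $a_1,a_2>0$, and is therefore at least $e^{-\beta|u|}/\mathbb Ee^{\beta|\omega_1|}$. So with probability at least $c$, the new value lies on the other side of $v$, at distance at least $v'$ from $v$. Consequently
$$\mathbb E[g_P\eta_j\mid\Pi]\ge c\,\mathbb E[r_j;|O_P|\le t\mid\Pi].$$

A polymer that locks an index of $P_{D+2}$ covers at least $(\kappa D-1)|P|/q\ge|P|/q$ of the sites $x_j$, $j\in P'$. If $P$ is useful, (4.3) shows that the $L_i$ make up at least half of $G(P_{D+2})$. So $\sum_{j\in P'}r_j\ge|P|/(2q)$ for useful $P$.

By (4.5), $\Sigma\ge cN\bar m$. Comparing with (4.6) gives $N^{3/2}\le C\log n\le C\log(1/F)$. Since $N\ge c\log(1/\delta)$, the proposition follows. ∎

## 5. The critical system is dilute

In this section $h=h_c$ unless stated otherwise. By gluing, the sequence $\mathbb E(J(1)Z_n)^s$ is supermultiplicative. It is therefore either bounded by $1$ or grows exponentially along a subsequence. The set of $s\in(0,1]$ for which it is bounded by $1$ is an interval $(0,\theta_*]$. Lemma 2 and (2.1) give $\theta\le\theta_*<1$. For $s\le\theta_*$ we have $\mathbb EY_n^s\le Cn^2$.

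**Lemma 5.** *Let $0<s\le\theta_*<\sigma\le1$, and let $\ell$ be as in Lemma 3. In either ensemble,*
$$\sum_{x=1}^n\mathbb Ey_x^s\le n^{\sigma/s-1+o(1)}\sum_{j\ge0}3^{-j}\,\mathbb E\big[\mathcal Z_{n+j\ell}^s\log(e+Y_{n+j\ell})\big].$$

*Proof.* Fix $a>0$. Let $Y_n^*$ be the total weight of the polymers in $[1,n]$ with $|\Pi|\ge n^a$. For $\delta=n^{-a/2}$ we have $Y_n^*\le e^{-n^{a/2}}Y_n(h_c+\delta)$. Lemma 1 and Proposition 4 give
$$\mathbb P(Y_n^*\ge n^{-A})=O(n^{-A})\quad\text{for every }A. \tag{5.1}$$

Partition $[1,n]$ from the left into intervals $I_1,\dots,I_r$, ending each one as soon as $Y(I_j)\ge n^{p+1}$. The last interval may fail to reach this value. By gluing, $r\le2\log(e+Y_n)$ for large $n$. So $|\Pi|\le2(n^a+1)\log(e+Y_n)$, unless $\Pi$ covers at least $n^a$ sites of some interval $I$ with $Y(I)<n^{p+1}$.

For any set of polymers, $\mathcal Z_n^s$ times its Gibbs probability is at most the $s$-th power of its weight. Cut at both ends of $I$, use independence, and sum over $I$. The exceptional case then contributes at most
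$$n^C\,\mathbb E[(Y_n^*\wedge n^{p+1})^s]$$
to $\mathbb E[\mathcal Z_n^s\langle|\Pi|\rangle]$. By (5.1) this decays faster than any power of $n$, whereas $\mathbb E\mathcal Z_n^s\ge cn^{-p}$. Since $a$ is arbitrary,
$$\mathbb E[\mathcal Z_n^s\langle|\Pi|\rangle]\le n^{o(1)}\mathbb E[\mathcal Z_n^s\log(e+Y_n)].$$

Iterating Lemma 3 gives $S_n\le C\sum_j4^{-j}\mathbb E[\mathcal Z_{n+j\ell}^s\langle|\Pi|\rangle]$. Finally, the inequality $\pi_x^s\le n^{-1}+n^{\sigma/s-1}\pi_x^\sigma$ gives
$$\sum_x\mathbb Ey_x^s\le\mathbb E\mathcal Z_n^s+n^{\sigma/s-1}S_n.\qquad∎$$

**Proposition 6.** *We have $\theta_*=\theta$, and $\chi(n):=\mathbb E\big[(\sum_{j\le n}Z_j)^\theta\big]=n^{o(1)}$.*

*Proof.* Suppose that $\theta_*>\theta$. Put $a=(p\theta_*-1)/2$ and $A=4p/a$. Choose $s<\theta_*<\sigma$ so close together that $ps-1\ge a$ and
$$u:=\sigma/s-1<\min(a/5,\theta/A).$$
Let $G(n)=\mathbb EZ_n^s$ and $\Gamma(N)=\sum_{n\le N}G(n)\le CN$.

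Since $\mathbb EY_n^{\theta_*}\le Cn^2$ and $G(n)\ge cn^{-p}$, we have $\mathbb E[Z_n^s\log(e+Y_n)]\le CG(n)\log(2n)$. In the pinned ensemble, $\mathbb Ey_x^s\ge cG(x)G(n-x)$ for $x<n$. Summing Lemma 5 over $n\le2N$ therefore gives $\Gamma(N)^2\le N^{u+o(1)}\Gamma(3N)$. Comparing the upper growth exponents of the two sides,
$$\Gamma(N)\le N^{u+o(1)}. \tag{5.2}$$

Let $Z_{n,m}$ be the part of $Z_n$ that comes from polymers with exactly $m$ atoms. Put $a_m=\sum_n\mathbb EZ_{n,m}^s$ and $C_s=\sum_dJ(d)^s<\infty$. Then $a_{m+m'}\le C_sa_ma_{m'}$.

Each $a_m$ is finite and continuous in $h$ near $h_c$, by dominated convergence. For the copolymer this uses $\mathbb E\xi_1^s<1$. That inequality holds because single atoms force $\mathbb E\xi_1^{\theta_*}\le1$, and $s<\theta_*$.

If $C_sa_m<1$ for some $m$, the same is true at some $h>h_c$. There $\sum_ja_j<\infty$, so $F(h)=0$, which is absurd. Hence $a_m\ge1/C_s$ for all $m$.

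A polymer with $m$ atoms and span $n\in(N,2N]$ has a gap or an atom of length at least $N/(2m)$. Splitting there, we get
$$\sum_{N<n\le2N}\mathbb EZ_{n,m}^s\le Cm\,\Gamma(2N)^2(N/m)^{1-ps}\le Cm^pN^{-a/2}.$$
So spans larger than $m^A$ contribute $o(1)$ to $a_m$. By concavity and (5.2),
$$cm\le\sum_{j\le m}\sum_{n\le m^A}\mathbb EZ_{n,j}^s\le m^{1-s}\Gamma(m^A)\le m^{1-s+Au+o(1)}.$$
This contradicts $Au<\theta<s$. Hence $\theta_*=\theta$.

Now use the free ensemble with $s=\theta$. By gluing and reflection symmetry, $\mathbb Ey_x^\theta\ge c\chi(\lfloor n/3\rfloor)^2$ for $n/3\le x\le2n/3$. Lemmas 5 and 2 give $\chi(\lfloor n/3\rfloor)^2\le n^{\sigma/\theta-1+o(1)}$. Let $\sigma\downarrow\theta$. ∎

From now on, fix $\sigma\in(\theta,1)$ such that
$$\zeta:=p\sigma-1<\theta/2,\qquad\text{and put }\gamma=p\sigma/2<3/4 .$$

We next introduce a weight that is large for polymers close to the ends of their block. For $\Pi\subset[1,n]$ with $d=\min\Pi$, put
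$$\rho_L(\Pi)=(n/d)^{p/2}\ \text{ if }d\ge2,\qquad\rho_L(\Pi)=(n|A_1|)^{p/2}\ \text{ if }d=1.$$
Define $\rho_R$ symmetrically, and let $\rho=\rho_L\rho_R\ge1$. For any $h$, with $R=R_n$ and $X=X_n$, define
$$\hat R=c_Jn^{-p}\sum_\Pi\rho(\Pi)W(\Pi),\qquad w=R^\sigma e^{-\zeta X}=e^X\Big(\frac R{1+R}\Big)^\sigma,\qquad\hat w=\hat R^\sigma e^{-\zeta X}.$$

**Proposition 7.** *At $h_c$, $\liminf_{n\to\infty}\mathbb E\hat w=0$.*

*Proof.* Fix $u\in(0,\theta/4]$. Since $\chi(N)N^{-u}\to0$, there are arbitrarily large $N$ such that
$$\chi(N)\le(N/d)^u\chi(d)\quad\text{for all }d\le N. \tag{5.3}$$
We average over $n\in(N/8,N/4]$.

Gluing gives $\chi(2n)\ge\chi(n)\,\mathbb E(1+cR_n)^\theta$. By (5.3), $\mathbb E[R\wedge R^\theta]\le Cu$. Since $w\le R^\sigma\wedge R^\theta$, it follows that $\mathbb Ew\le Cu^\sigma$.

Fix $v\in(0,1)$, and take $N>1/v$. Let $\partial$ be the set of polymers for which $\min\Pi$ or $n+1-\max\Pi$ is at most $vN$. Outside $\partial$ we have $\rho\le v^{-p}$. On $\partial$ we use $e^{-\zeta X}\le R^{\theta-\sigma}$ and Jensen's inequality. This gives
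$$\hat w\le v^{-p\sigma}w+\Big(c_Jn^{-p}\sum_{\Pi\in\partial}\rho(\Pi)^{p\sigma}W(\Pi)\Big)^\theta. \tag{5.4}$$

For powers of two $d,d'$, let $Y_{d,d'}(n)$ be the weight of the polymers with $\min\Pi\in[d,2d)$ and $n+1-\max\Pi\in[d',2d')$. By reflection symmetry it suffices to treat $d\le d'$.

Let $Y^{(d)}$ be the weight of all polymers in $[1,N/4]$ with $\min\Pi\in[d,2d)$. Shift these by one site, and glue them to polymers in $[1,d]$ that start at $1$. This gives $\chi(N)\ge c\chi(d)d^{-1}\mathbb E(Y^{(d)})^\theta$. Also $\sum_{n\le N/4}Y_{d,d'}(n)\le d'Y^{(d)}$. By concavity and (5.3),
$$\sum_{n\le N/4}\mathbb EY_{d,d'}(n)^\theta\le CN^{1-\theta}d'^\theta\,d\,(N/d)^{\theta/4}. \tag{5.5}$$

First ignore the atom lengths in $\rho$. The expectation of the last term of (5.4), averaged over $n$, is then at most
$$C\sum_{\substack{d\le d'\le N\\ d\le vN}}(d/N)^{1-\gamma-\theta/4}(d'/N)^{\theta-\gamma},$$
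where $d,d'$ run over powers of two. The first exponent is positive, and so is the sum of the two exponents. Hence this expression tends to $0$ as $v\to0$, uniformly in $N$ and $u$.

For the copolymer we must restore the atom lengths. Sort the polymers by the lengths $l,l'$ of the atoms touching the two ends of the block, using the value $1$ if there is no such atom. Replace each such atom by its innermost site. This yields a polymer in a block of $n-l-l'+2$ sites with the same $d,d'$, to which (5.5) applies. The removed disorder is independent of the rest. So the bound is multiplied by at most
$$C\sum_{l,l'}(ll')^\gamma(\mathbb E\xi_1^\theta)^{l+l'-2},$$
which is finite by (1.1). The single atom $[1,n]$ contributes an exponentially small amount.

Now choose $v$ small, then $u$ small, then $N$ large. ∎

## 6. One renormalisation step

We return to general $h$. Let $R^x$ and $\hat R^x$ be the parts of $R$ and $\hat R$ that come from polymers covering $x$. Define finite measures on $[0,\infty)$ by
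$$\mu(g)=\mathbb E[w\,g(X)],\qquad\nu(g)=\sum_x\mathbb E[(R^x)^\sigma e^{-\zeta X}g(X)].$$
Define $\hat\mu$ and $\hat\nu$ in the same way, using $\hat w$ and $\hat R^x$. Thus $\mu\le\hat\mu$ and $\nu\le\hat\nu$. Convolution is denoted by $*$.

Let $B$ be a large integer and $b=\log B$. From now on, $C$ does not depend on $B$, while $C_B$ may. Put
$$\varepsilon=\mu(1),\quad\hat\varepsilon=\hat\mu(1),\quad M=\mu(x),\quad V=\mu(e^{-x/b}),\quad\hat V=\hat\mu(e^{-x/b}).$$

Join $B$ consecutive blocks of length $n\ge n_B$, where $n_B$ is large. Quantities of the resulting parent block carry a superscript $+$. For nonempty $S\subset[1,B]$, let $R_S$ be $c_Jn^{-p}$ times the weight of the polymers that visit exactly the blocks in $S$. With $T=\sum_SR_S$,
$$R^+=B^{-p}T,\qquad X^++b=\theta\log(B^p+T),\qquad w^+=B^{-1}T^\sigma e^{-\zeta(X^++b)}.$$

For a pair $\{i,j\}$ write $d=|i-j|$. Call the pair *far* if $d\ge3$, and *close* otherwise. We have $R_{\{i\}}=R_i$, and
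$$\begin{gathered}R_{\{i,j\}}\ge(d+2)^{-p}R_iR_j,\qquad R_{\{i,j\}}\le(d-2)^{-p}R_iR_j\ \text{ for far pairs},\\ C_B^{-1}\prod_{i\in S}R_i\le R_S\le C^{|S|}\prod_{i\in S}\hat R_i .\end{gathered} \tag{6.1}$$
All but the last bound follow directly from $J(d)\sim c_Jd^{-p}$.

For the last bound, cut at the block boundaries. The factor $J$ between consecutive pieces $\Pi',\Pi''$ is at most $Cn^{-p}\rho_R(\Pi')\rho_L(\Pi'')$. The same factor pays for splitting an atom, because $U(l+l')\le C(ll')^{p/2}U(l)U(l')$. If an atom is split into three or more parts, with end parts of lengths $l,l'$, the product of these factors and of the $U$'s of the parts is of order $(ll')^{-p/2}\ge n^{-p}$. This again suffices.

Let $\hat R_S$ be $R_S$ with the parent's weight $\rho$ inserted. The argument above did not use the two outer factors $\rho_L,\rho_R$, so $\hat R_S\le C_B\prod_{i\in S}\hat R_i$. Moreover,
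$$\hat R_{\{i\}}\le\Big(\frac{B^2}{(i-1)(B-i)}\Big)^{p/2}R_i\quad(1<i<B),\qquad\hat R_{\{i\}}\le(2B)^{p/2}\hat R_i\quad(i=1,B). \tag{6.2}$$
All these bounds hold term by term. In particular, the upper bounds hold with a superscript $x$ on the left side and on the factor of the block containing $x$.

The lower bounds in (6.1) give
$$X^++b\ \ge\ X_i,\qquad X^++b\ \ge\ X_i+X_j-\log(d+2),\qquad X^++b\ \ge\ \sum_{i\in S}X_i-C_B . \tag{6.3}$$

Call $g:\mathbb R\to(0,\infty)$ *tame* if $\log g$ is $(1/b)$-Lipschitz.

**Lemma 8.** *For tame nondecreasing $g$,*
$$\mu^+(g)\le\mu(g(\cdot-b))+b\,\mu*\mu(g)+C\hat\mu*\hat\mu(g)+C_B\sum_{r=3}^B\hat\mu^{*r}(g), \tag{6.4}$$
$$\nu^+(g)\le\nu(g(\cdot-b))+2b\,\nu*\mu(g)+C\hat\nu*\hat\mu(g)+C_B\sum_{r=2}^B\hat\nu*\hat\mu^{*r}(g). \tag{6.5}$$
*There is $C_1\ge1$, independent of $B$, such that for all tame $g$ and for $\lambda\in\{\mu,\nu\}$,*
$$\hat\lambda^+(g)\le C_1\lambda(g)+\tfrac14\hat\lambda(g)+C_B\sum_{r=1}^B\hat\lambda*\hat\mu^{*r}(g). \tag{6.6}$$

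*Proof.* Use $T^\sigma\le\sum_SR_S^\sigma$. Since $b\ge1/\zeta$, the function $e^{-\zeta x}g(x)$ is nonincreasing. So in each term we may replace $X^+$ by its lower bound from (6.3). For nondecreasing $g$, the terms of $w^+g(X^+)$ are then bounded as follows.

- A singleton gives $B^{-1}w_ig(X_i-b)$.
- A far pair gives $B^{-1}(d-2)^{-p\sigma}(d+2)^\zeta w_iw_jg(X_i+X_j)$. The coefficient is at most $(Bd)^{-1}(1+C/d)$, and these numbers sum to at most $b+C$.
- Each of the at most $2B$ close pairs gives $CB^{-1}\hat w_i\hat w_jg(X_i+X_j)$.
- Any larger $S$ gives $C_B\,g(\sum_SX_i)\prod_S\hat w_i$.

Taking expectations proves (6.4). The proof of (6.5) is the same, except that the site $x$ may lie in either block of a pair.

For (6.6), bound every term with $|S|\ge2$ as in the last item, using tameness in place of monotonicity. For singletons use (6.2) and $g(x-b)\le e\,g(x)$. Since $\gamma<1$, the coefficients of the interior blocks sum to at most a constant. Those of the two end blocks sum to $O(B^{\gamma-1})$, which is at most $1/4$ for large $B$. ∎

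We also need one two-sided estimate. Call a block *big* if $X\ge4b$, and *small* otherwise.

**Lemma 9.** *Let $0\le\kappa\le1$, $g(x)=\kappa^{-1}\sin\kappa x$ and $G(x)=(1+x)\wedge\kappa^{-1}$. For $\kappa=0$ this means $g(x)=x$ and $G(x)=1+x$. If $\hat\varepsilon$ is small enough in terms of $B$, then*
$$\mu^+(g)=\mu(g)+b\,\mu(\cos\kappa x)\,(2\mu(g)-1)+\mathrm{err},$$
$$|\mathrm{err}|\le C\hat\varepsilon\hat\mu(G)+C_B\big(V(1+\mu(G))+\kappa\varepsilon+\varepsilon^2\big).$$
*For $\kappa=0$, the lower bound on $\mathrm{err}$ holds with $\varepsilon\mu(G)$ in place of $\hat\varepsilon\hat\mu(G)$.*

*Proof.* Regard $\Psi=w^+g(X^+)$ as a function of $T$. Both $|\Psi|$ and $|T\Psi'|$ are at most $Cw^+G(X^+)$, which increases with $T$. Hence, for $0\le T'\le T$,
$$|\Psi(T)-\Psi(T')|\le C(1-T'/T)^\sigma w^+G(X^+)=CB^{-1}(T-T')^\sigma e^{-\zeta(X^++b)}G(X^+).$$
The function $G$ is nondecreasing and subadditive, and $e^{-\zeta y}G(y)\le Ce^{-\zeta x}G(x)$ for $y\ge x\ge0$. So the cost of deleting terms $R_S$ from $T$ can be bounded as in Lemma 8.

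First delete the close pairs and all $S$ with $|S|\ge3$. This changes $\mathbb E\Psi$ by at most $C\hat\varepsilon\hat\mu(G)$. For $\kappa=0$ it can only decrease $\Psi$. Hats are not used again in this proof.

Next delete the remaining terms that involve a small block. The first bound in (6.3), and the second for far pairs, are still valid after the first deletion. Since $\mu([0,4b))\le e^4V$, the cost is at most $C_BV(1+\mu(G))$.

What remains of $T$ depends only on the big blocks. A big block has $w\ge e^X/2$, so a given block is big with probability at most $2B^{-4}\varepsilon$. If no block is big, then $\Psi=0$. There are three other cases.

*Exactly one big block $i$.* Here $B\Psi=w_ig(X_i-b)+O(C_Bw_iG(X_i)/R_i)$. Since $|g''|\le\kappa$, the total contribution is
$$\mu(g)-b\mu(g')+O\big(\varepsilon\mu(G)+C_B(V+\kappa\varepsilon)\big).$$

*Exactly two big blocks, forming a far pair.* The remaining sum is $d^{-p}R_iR_j(1+O(1/d))$. Since $|g'|\le1$,
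$$\Psi=(Bd)^{-1}w_iw_j\,(1+O(1/d))\,\big(g(X_i+X_j)+O(b)\big).$$
The sum of $(Bd)^{-1}$ over far pairs is $b+O(1)$. The total contribution is
$$b\,\mu*\mu(g)+O\big(\varepsilon\mu(G)+C_B(V\mu(G)+\varepsilon^2)\big).$$

*Two close big blocks, or at least three big blocks.* In the first case $|\Psi|\le CB^{-1}(w_iG(X_i)+w_jG(X_j))$. In the second, $|\Psi|\le C_BG(\sum X_i)\prod w_i$, where the sum and product run over the big blocks. Both cases contribute $O(\varepsilon\mu(G))$.

Finally, $g(x+y)=g(x)g'(y)+g'(x)g(y)$, so $\mu*\mu(g)=2\mu(g)\mu(g')$. ∎

## 7. The renormalisation flow

Fix $a\in(0,1/10)$. We choose, in this order, $\Lambda$ large, $\eta$ small, $B$ large and $u_0$ small. Each choice depends on the previous ones.

By Proposition 7 and continuity, there are $n_0\ge n_B$ and $\delta_0>0$ such that $\hat\varepsilon\le u_0$ at size $n_0$ for all $h\in[h_c,h_c+\delta_0]$. We consider only these $h$. Constants $c,C$ depend on none of these choices. Constants $c_*,C_*$ may depend on all of them, but not on $h$ or on the level $k$.

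A subscript $k$ now refers to blocks of size $n_k=n_0B^k$. Put
$$H(k,j)=b\sum_{k\le i<j}\varepsilon_i,\qquad\Theta_k=e^{2H(0,k)},\qquad k(h)=\inf\{k:M_k>\tfrac12+2\eta\}.$$
Write $\bar x=\max(x+6b,3b)$. The functions $\bar x^r$ with $|r|\le3$ are tame.

Suppose that $\hat\varepsilon_i$ is small enough in terms of $B$ for $k\le i<j$. By (6.6), for $g=e^{-x/b}$ or $g=\bar x^r$ with $0\le r\le3$,
$$\hat\mu_{i+1}(g)\le C_1\mu_i(g)+\tfrac12\hat\mu_i(g). \tag{7.1}$$
Summing this for $g=1$ gives
$$\sum_{i=k}^j\hat\varepsilon_i\le2\hat\varepsilon_k+CH(k,j)/b. \tag{7.2}$$
Let $\|g\|_i=\max(2C_1\mu_i(g),\hat\mu_i(g))$. For $g=\bar x^r$, (6.4) and (7.1) give $\|g\|_{i+1}\le(1+Cb\hat\varepsilon_i)\|g\|_i$. Hence
$$\hat\mu_j(\bar x^r)\le Ce^{CH(k,j)}\hat\mu_k(\bar x^r),\qquad0\le r\le3. \tag{7.3}$$
For $g=2-e^{-(x+b)_+/b}$, (6.4) gives $\mu_{i+1}(g)\le\mu_i(g)-V_i/2+Cb\hat\varepsilon_i^2$. Summing, and using (7.1),
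$$\sum_{i=k}^j\hat V_i\le C\hat\varepsilon_k+Cb\sum_{k\le i<j}\hat\varepsilon_i^2 . \tag{7.4}$$

By (7.3) with $r=0$ and induction, the smallness assumption holds automatically if $H(k,j)$ is at most a given constant and $\hat\varepsilon_k$ is small enough. We use this without further comment.

**Lemma 10.** *For finite $k\le k(h)$,*
$$\hat\varepsilon_k\le\Lambda^Cu_0,\qquad\hat\varepsilon_k+\sum_{k\le j\le k(h)}\hat V_j\le\frac{C_*}{k+1},\qquad\Theta_k\le C_*(k+1)^{2+a}.$$

*Proof.* We divide time into stages. Suppose a stage starts at $k<k(h)$ with $\hat\varepsilon_k\le u\le u_0$. Put
$$L=\lceil\Lambda/(bu)\rceil,\qquad\kappa=u/\Lambda,\qquad I_j=\tfrac12-\mu_j(\kappa^{-1}\sin\kappa x).$$

We first show that $I_k\ge c\Lambda^{-2}$. This is clear if $M_k\le1/4$. Otherwise, the region $x\ge1/(8u)$ contributes at least $1/8$ to $M_k$. In that region $x-\kappa^{-1}\sin\kappa x\ge c\Lambda^{-2}x$. So $I_k\ge c\Lambda^{-2}-2\eta$, which suffices by the choice of $\eta$.

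Now let $j\le k+L$ satisfy $j<k(h)$ and $H(k,j)\le2\log\Lambda$. By (7.3) and (7.4), we have $\hat\varepsilon_i\le\Lambda^Cu$ on $[k,j]$ and $\sum_{i=k}^jV_i\le\Lambda^Cu$. Lemma 9, with $\hat\mu(G)\le\hat\varepsilon/\kappa$, gives
$$I_{i+1}=\big(1+2b\mu_i(\cos\kappa x)\big)I_i-\mathrm{err}_i,\qquad\sum_{k\le i<j}|\mathrm{err}_i|\le\Lambda^C(b^{-1}+C_Bu).$$
Since $M_i\le1$, we have $\mu_i(\cos\kappa x)\ge\varepsilon_i-\kappa$. Also $b\kappa L\le2$. So the product of the multipliers from time $k$ to time $i$ is at least $ce^{2H(k,i)}$. By the choice of $B$ and $u_0$,
$$2\ge I_j\ge c\Lambda^{-2}e^{2H(k,j)}.$$
Thus $H(k,j)\le\log\Lambda+C$. Since $\Lambda$ is large, induction removes the restriction $H\le2\log\Lambda$. We obtain
$$H(k,j)\le\log\Lambda+C\quad\text{for all }j\le(k+L)\wedge k(h).$$

If $k+L\ge k(h)$, this is the last stage. Otherwise, by (7.2), some $j\in(k+L/2,k+L]$ has $\hat\varepsilon_j\le u/\Lambda'$, where $\Lambda'=\Lambda/(C\log\Lambda)\ge2$. Start the next stage at this $j$, with $u/\Lambda'$ in place of $u$.

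During stage $r=0,1,\dots$ we then have
$$c_*\Lambda'^r\le k+1\le C_*\Lambda'^r,\qquad\hat\varepsilon_k\le\Lambda^Cu_0\Lambda'^{-r},\qquad\Theta_k\le(C\Lambda^2)^{r+1}.$$
For large $\Lambda$ we have $C\Lambda^2\le\Lambda'^{2+a}$. This proves the bounds on $\hat\varepsilon_k$ and $\Theta_k$. The bound on $\hat V$ follows from (7.4). ∎

Since $X\le C(1+w)$, Lemma 1 gives
$$F\le C\,n_k^{-1}\log n_k\quad\text{whenever }\varepsilon_k\le1. \tag{7.5}$$
In particular, $k(h)<\infty$ for $h>h_c$.

**Lemma 11.** *Suppose that $k\le k(h)$ and $M_k\ge\frac12+\eta$. Put $t=2+\hat\mu_k(\bar x^3)^{1/2}$. Then $F(h)\ge n_k^{-1}e^{-C_*t\log t}$.*

*Proof.* Consider times $j\ge k$ up to which $\frac12+\frac\eta2\le M_j\le2C_0$ and $H(k,j)\le4C_0/\eta$. At such times, the last statement of Lemma 9 gives
$$M_{j+1}\ge M_j+\tfrac\eta2b\varepsilon_j-C_BV_j.$$
By (7.2)–(7.4) and the choice of $u_0$, the sum of the terms $C_BV_j$ is at most $\eta/2$. So
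$$M_{j+1}\ge\tfrac12+\tfrac\eta2+\tfrac\eta2H(k,j+1).$$
Hence the stated conditions persist until $M_j$ exceeds $2C_0$.

Up to and including that time, (7.3) gives $\mu_j(x^3)\le C_*t^2$. By Hölder's inequality,
$$\varepsilon_j\ge\big(M_j^3/\mu_j(x^3)\big)^{1/2}\ge c_*/t.$$
So $M_j>2C_0$ for some $j\le k+C_*t$.

At the first such $j$, the third moment bound gives $\mu_j(x\mathbf 1_{x\le C_*t})>C_0$ for a large enough $C_*$. Since $w\le e^X$, Lemma 2 yields $n_jF\ge e^{-C_*t\log t}$. Finally, $n_j\le n_kB^{C_*t}$. ∎

Since $F(h_c)=0$, it follows that
$$M_k(h_c)<\tfrac12+\eta\quad\text{for all }k. \tag{7.6}$$
Each $M_k$ is continuous and increasing in $h$. So $k(h)$ is nonincreasing, and $k(h)\to\infty$ as $h\downarrow h_c$.

**Lemma 12.** *There is $k_1\ge1$ such that, for $h>h_c$ and $k_1\le k\le k(h)$,*
$$\hat\mu_k(\bar x)\le3C_1,\qquad M_k\ge\tfrac12-\eta, \tag{7.7}$$
$$\hat\mu_k(\bar x^3)\le C_*k^{2+4a},\qquad\hat\mu_k(\bar x^{1+a})\le C_*k^{2a},\qquad\Theta_k\ge c_*k^{2-2a}. \tag{7.8}$$

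*Proof.* Write $m_r=\mu(\bar x^r)$, so that $m_1=M+6b\varepsilon$. Before time $k(h)$ we have $m_1\le1$. The first bound in (7.7) therefore follows from (7.1), with $k_1$ independent of $h$.

Suppose that $M_k<\frac12-\eta$. Consider times $j\ge k$ up to which $m_1(j)\le\frac12-\frac\eta2$ and $H(k,j)\le1/\eta$. By (7.1), the bound $\hat\mu_j(\bar x)\le3C_1$ persists at these times. So (6.4) gives
$$m_1(j+1)\le m_1(j)+b\varepsilon_j(2m_1(j)-1)+C\hat\varepsilon_j .$$
Summing with (7.2), we get
$$0\le m_1(j+1)\le\tfrac12-\tfrac\eta2-\tfrac\eta2H(k,j+1).$$
Both conditions therefore hold forever. Then $\varepsilon_j\le1$ for all $j$, and (7.5) gives $F(h)=0$. This contradiction proves (7.7).

For $k_1\le k<k(h)$, apply (6.4) to $\bar x^3$, using $\overline{x+y}\le\bar x+\bar y$:
$$m_3^+\le(1+2b\varepsilon)m_3+3b(2m_1-1)m_2+3b^2m_1+C\hat\varepsilon\hat\mu(\bar x^3).$$
Here $|2m_1-1|\le6\eta$. Hölder's inequality gives $m_1m_2\le\varepsilon m_3$ and $m_1^3\le\varepsilon^2m_3$. Together with (7.1), this yields
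$$\|\bar x^3\|_{k+1}\le\big(1+(2+C\eta)b\varepsilon_k+C\hat\varepsilon_k\big)\|\bar x^3\|_k .$$
By (7.2), $\hat\mu_k(\bar x^3)\le C_*\Theta_k^{1+a}$. Lemma 10 now gives the first bound in (7.8). The second follows by interpolation with (7.7).

Finally, $\varepsilon_k\ge cm_3^{-1/2}\ge c_*\Theta_k^{-(1+a)/2}$. So $\Theta_k^{(1+a)/2}$ increases by at least $c_*$ at each step, which gives the third bound. ∎

## 8. The response to a change of $h$

We now show that the derivative in $h$ of the first moment grows like $k^2$, up to $k^{O(a)}$. We use a slightly concave test function for the upper bound and a slightly convex one for the lower bound. In each case the curvature absorbs the error $|M_k-\frac12|\le2\eta$.

Throughout this section $h>h_c$. We take $\Lambda$ so large that $(\Lambda/8)^a\ge8$, and $\eta$ so small that $\eta\Lambda$ is much smaller than $a$. By (7.7),
$$\mu_k\big(y\,\mathbf 1_{y\ge1/(8\varepsilon_k)}\big)\ge\tfrac14,\qquad k_1\le k\le k(h). \tag{8.1}$$

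**Lemma 13.** *For $k_1\le k\le k(h)$, $\nu_k(\bar x^{1-a})\le C_*k^{2+4a}$.*

*Proof.* Let $\varphi=\bar x^{1-a}$ and $\psi=(1-a)\bar x^{-a}$. Both are tame. On $(-3b,\infty)$, $\varphi$ is concave with derivative $\psi$. Fix $k<k(h)$.

For $x,y\ge0$ we have $\varphi(x-b)\le\varphi(x)-b\psi(x)$ and
$$\varphi(x+y)-\varphi(x)\le\min\big(y\psi(x),\,y^{1-a}\big).$$
If $\bar x\le1/(\Lambda\varepsilon)$ and $y\ge1/(8\varepsilon)$, then $y^{1-a}\le y\psi(x)/2$. So, by (8.1),
$$\varphi(x-b)+2b\int\varphi(x+y)\mu(dy)\le(1+2b\varepsilon)\varphi(x)+b\psi(x)\Big(4\eta-\tfrac14\mathbf 1_{\bar x\le1/(\Lambda\varepsilon)}\Big).$$
When $\bar x>1/(\Lambda\varepsilon)$ we have $\psi\le\Lambda\varepsilon\varphi$. So for all $x\ge0$ the right side is at most $(1+(2+a)b\varepsilon)\varphi(x)-\eta b\psi(x)$.

By (6.5) and (7.7), there is $C_2$, independent of $B$, such that
$$\nu^+(\varphi)\le(1+(2+a)b\varepsilon)\nu(\varphi)-\eta b\,\nu(\psi)+C\hat\varepsilon\hat\nu(\varphi)+C_2\hat\nu(\psi).$$
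Also $\hat\mu(y^{1-a})\le C\hat\varepsilon^a$, $\varphi\ge1$, and $\psi$ is nonincreasing. So (6.6) gives
$$\hat\nu^+(g)\le C_1\nu(g)+\tfrac12\hat\nu(g)\quad\text{for }g\in\{\varphi,\psi\}.$$

Let $A=\nu(\varphi)+2C_2\hat\nu(\psi)$. Since $\eta b\ge2C_1C_2$,
$$A^+\le(1+(2+a)b\varepsilon)A+C\hat\varepsilon\hat\nu(\varphi).$$
Thus $\max(2C_1A,\hat\nu(\varphi))$ grows at each step by a factor at most $1+(2+a)b\varepsilon+C\hat\varepsilon$. By (7.2) and Lemma 10, it is at most $C_*\Theta_k^{1+a}\le C_*k^{2+4a}$. ∎

**Lemma 14.** *Let $\varphi(x)=x^{1+a}\mathbf 1_{x\ge4b}$. There is $k_2$, independent of $h$, such that at each level $k_2\le k\le k(h)$,*
$$\mathbb E[w\,\varphi(X)\,\partial_h\log R]\ge c_*k^{2-4a}.$$

*Proof.* We will choose $k_2\ge k_1$ at the end. Until then, no constant depends on it.

**A recursive lower bound.** We attach to each block of level at least $k_2$ a number $N$ with $0\le N\le\partial_h\log R$, which vanishes on small blocks. At level $k_2$, let $N$ be the indicator that the block is big. This is allowed because $\partial_h\log R\ge1$.

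For a parent block, let $S$ be its set of big children. Put $T_0=R_i$ if $S=\{i\}$, put $T_0=(d+2)^{-p}R_iR_j$ if $S=\{i,j\}$ is a far pair, and put $T_0=0$ otherwise. Define
$$N^+=\frac{T_0}T\,\mathbf 1_{X^+\ge4b}\sum_{i\in S}N_i .$$
Since (6.1) holds term by term, $N^+\le\partial_h\log T$.

Put $\lambda(g)=\mathbb E[Nwg(X)]$ and $\hat\lambda(g)=\mathbb E[N\hat wg(X)]$. It suffices to bound $\lambda_k(\varphi)$ from below. Let $\lambda_k^*=\max_{k_2\le j\le k}\lambda_j(\varphi)$. By (7.7), $\lambda_{k_2}(\varphi)\ge1/4$.

**Control of $\hat\lambda$.** Inequality (6.6) also holds for this $\lambda$, when $g$ is tame and nondecreasing. To see this, multiply the pointwise bounds in its proof by $\sum_iN_i\ge N^+$. In a term whose set of blocks does not contain $i$, use $N_i\le N_i\hat w_i$ and add $i$ to the set.

Let $\psi=\bar x^{1+a}$, so that $\psi\le7\varphi$ on $[4b,\infty)$. By (7.8),
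$$\hat\lambda^+(1)\le C_1\lambda(1)+\tfrac12\hat\lambda(1),\qquad\hat\lambda^+(\psi)\le C_1\lambda(\psi)+\tfrac12\hat\lambda(\psi)+C_*k^{2a}\hat\lambda(1).$$
Since $\hat\lambda_{k_2}\le\hat\mu_{k_2}$, it follows that
$$\hat\lambda_k(\psi)\le C_*k^{2a}\lambda_k^*. \tag{8.2}$$

**One step.** Let $k<k(h)$. Fix a singleton or a far pair $S$. Condition on its blocks, and assume that they are big. Put $T_S=\sum_{\emptyset\ne S'\subset S}R_{S'}$ and $Q=\prod_{i\in S}\hat R_i/R_i$. By (6.1),
$$T/T_S-1\le C_BQ\Big(\prod_{l\notin S}(1+\hat R_l)-1\Big).$$
A big block has $\hat R_l\ge1$. Therefore
$$\frac{T_S}T\,\mathbf 1\{\text{no other block is big}\}\ge1-C_B\sum_{l\notin S}(1\wedge Q\hat R_l).$$
Since $1\wedge Q\hat R\le2Q^\sigma\hat we^{-X}$, the conditional expectation of the left side is at least $1-C_BQ^\sigma\hat V$.

The function $\Psi(T)=w^+\varphi(X^+)$ is nondecreasing, so $\Psi(T)\ge\Psi(T_0)$. For a singleton,
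$$w_i\big(\varphi(X_i)-b\varphi'(X_i)-C_B\big)\le B\Psi(T_0)\le w_i\varphi(X_i).$$
For a far pair,
$$\frac{1-C/d}{Bd}\,w_iw_j\,\varphi(X_i+X_j-3b)\le\frac{T_0}{T_S}\Psi(T_0)\le Cw_iw_j\,\varphi(X_i+X_j).$$

Sum over $S$. In the error terms, the factor $Q^\sigma$ turns each $w$ into $\hat w$. Using (7.8) and (8.2), we obtain
$$\lambda_{k+1}(\varphi)\ge\lambda_k(\mathcal L)-C_*k^{4a}\hat V_k\lambda_k^*,$$
where, for $x\ge4b$,
$$\mathcal L(x)=\varphi(x)-b\varphi'(x)-C_B+(2b-C)\int_{y\ge4b}\varphi(x+y-3b)\,\mu(dy).$$

Write $\varphi(x+y-3b)=\varphi(x)+(y-3b)\varphi'(x)+r(x,y)$. By convexity, $r\ge0$. By (7.7),
$$\mathcal L(x)\ge\big(1+(2b-C)\varepsilon-CbV\big)\varphi(x)-4\eta b\varphi'(x)-C_B+b\int_{y\ge4b}r(x,y)\,\mu(dy).$$
We handle the loss $4\eta b\varphi'(x)+C_B$ in two ways.

- Suppose $x\le1/(\Lambda\varepsilon)$. For $y\ge1/(8\varepsilon)$ we have $r\ge(y-3b)^{1+a}-2yx^a\ge y^{1+a}/2$. By (8.1), the last term is at least $b(8\varepsilon)^{-a}/8$. This exceeds the loss.
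- Suppose $x>1/(\Lambda\varepsilon)$. Since $u_0$ is small, the loss is at most $5\eta b\varphi'(x)\le10\eta\Lambda b\varepsilon\varphi(x)$.

In both cases $\mathcal L\ge(e^{2(1-a)b\varepsilon}-CbV)\varphi$. Hence
$$\lambda_{k+1}(\varphi)\ge e^{2(1-a)b\varepsilon_k}\lambda_k(\varphi)-e_k\lambda_k^*,\qquad e_k=C_*k^{4a}\hat V_k .$$

**Iteration.** By Lemma 10 and $4a<1$, we can choose $k_2$ so that $\sum_{k_2\le k\le k(h)}e_k\le1/4$ for all $h$. Summing the last inequality from the time at which $\lambda_k^*$ is attained gives $\lambda_k(\varphi)\ge\frac34\lambda_k^*$. So
$$\lambda_{k+1}(\varphi)\ge(1-2e_k)\,e^{2(1-a)b\varepsilon_k}\lambda_k(\varphi).$$
By (7.8), $\lambda_k(\varphi)\ge c_*\Theta_k^{1-a}\ge c_*k^{2-4a}$. ∎

## 9. Proof of the Theorem

Let $h=h_c+\delta$ and $k=k(h)$, with $\delta$ small, so that $k$ is large. Since $k(h')\ge k$ for $h'\in(h_c,h]$, Lemmas 13 and 14 apply at level $k$ for all these $h'$.

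**The free energy in terms of $k$.** Combining (7.5), Lemma 11 and (7.8),
$$c_*k\le\log(1/F(h))\le C_*k^{1+3a}. \tag{9.1}$$

**A lower bound on $\delta$.** Let $g(x)=x\wedge k^2$, so that $g\le k^{2a}\bar x^{1-a}$. The derivative of $\log(wg(X))$ with respect to $\log R$ is at most $2$. Also
$$\partial_h\log R=\sum_xR^x/R\le\sum_x(R^x/R)^\sigma.$$
By Lemma 13, $\partial_h\mu_k(g)\le2k^{2a}\nu_k(\bar x^{1-a})\le C_*k^{2+6a}$ on $(h_c,h]$.

Moreover, $0\le M_k-\mu_k(g)\le k^{-4}\mu_k(x^3)$. By (7.6), (7.8) and the definition of $k(h)$,
$$\eta\le M_k(h)-M_k(h_c)\le C_*k^{-2+4a}+C_*\delta k^{2+6a}.$$
Hence $\delta\ge c_*k^{-2-6a}$.

**An upper bound on $\delta$.** Let $\varphi$ be as in Lemma 14. The derivative of $\log w$ with respect to $\log R$ is at least $\theta$, and $\varphi(X)$ is nondecreasing in $h$. Integrating Lemma 14 over $(h_c,h]$ and using (7.8) at $h$, we get
$$c_*\delta k^{2-4a}\le\mu_k(\varphi)\le C_*k^{2a}.$$
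Hence $\delta\le C_*k^{-2+6a}$.

Together with (9.1), these two bounds show that every limit point of
$$\frac{\log\log(1/F(h_c+\delta))}{\log(1/\delta)}\qquad(\delta\downarrow0)$$
lies in the interval $\big[\frac1{2+6a},\frac{1+3a}{2-6a}\big]$. Since $a>0$ is arbitrarily small, the Theorem follows. ∎
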